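\documentclass[a4paper,11pt]{article}

\usepackage{fullpage}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{enumerate}
\usepackage{colortbl}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Ball}{\mathrm{Ball}}
\newcommand{\crs}{\mathrm{cr}}

\title{Almost Optimal Distance Queries in Directed Planar Graphs\\ with Failures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We consider exact distance queries in a directed planar graph with polynomially bounded integer lengths, where a query also names up to $k$ vertices or arcs that have failed. Even for one failure, the known data structures need quadratic space to reach polylogarithmic query time, and about $\sqrt n$ query time if the space is close to linear. For every constant $k$ we give a data structure with $n^{1+o(1)}$ space and $\log^{6+o(1)}n$ query time. It rests on two facts. A shortest path that avoids the failures consists of a few shortest paths in a small fixed family of subgraphs. The position of this path among all the paths that leave its source can be predicted, up to a few candidates, from a small number of stored example queries.
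\end{abstract}

\section{Introduction}

Distance queries in a fixed planar graph are by now well understood. The data structure of Fakcharoenphol and Rao \cite{FR06} has $\tilde O(n)$ space and $\tilde O(\sqrt n)$ query time. Nussbaum \cite{N11} and Mozes and Sommer \cite{MS12} refined the tradeoff of $O(S)$ space against $\tilde O(n/\sqrt S)$ query time. Cohen-Addad, Dahlgaard and Wulff-Nilsen \cite{CDW17} broke this tradeoff using Voronoi diagrams. Their approach led to the data structure of Charalampopoulos et al.~\cite{CGL23}, with $n^{1+o(1)}$ space and $\log^{2+o(1)}n$ query time, which Mozes and Prigan \cite{MP26} construct in $n^{1+o(1)}$ time.

Much less is known when the graph is subject to \emph{failures}. Here a query consists of two vertices $u,v$ and a set $F$ of at most $k$ vertices or arcs. It asks for the length of the \emph{replacement path}, the shortest path from $u$ to $v$ in $G-F$. Throughout the paper $k$ is a constant.

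For general directed graphs, Demetrescu et al.~\cite{DTCR08} handle one failure with $\tilde O(n^2)$ space and constant query time. Duan and Pettie \cite{DP09} handle $k\ge2$ failures with $\tilde O(n^k)$ space and $\tilde O(1)$ query time. For edge failures in undirected graphs, Dey and Gupta \cite{DG24} obtain $\tilde O(n^2)$ space and $\tilde O(1)$ query time.

For planar graphs and one failure, Baswana, Lath and Mehta \cite{BLM12} obtain $\tilde O(n^2/q)$ space and $\tilde O(q)$ query time, for $q\in[1,\sqrt n]$. Charalampopoulos, Mozes and Tebeka \cite{CMT22}, whose work is the closest to ours, handle $k$ failures with $\tilde O(n)$ space and $\tilde O(\sqrt n)$ query time, or with $n^{k+1+o(1)}/q^{2k}$ space and $\tilde O(q)$ query time. Italiano, Karczmarz and Parotsidis \cite{IKP21} point out that $o(n^2)$ space with polylogarithmic query time is not known even for one failure. Near-optimal bounds are known for reachability \cite{IKP21} and for approximate distances \cite{ACG12,BCG25}, in directed graphs with a single failure and in undirected graphs with several.

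We show that a constant number of failures costs almost nothing: $n^{1+o(1)}$ space and $\log^{6+o(1)}n$ query time suffice, in directed graphs and for failed vertices of any degree. Table \ref{table:sum} compares the bounds. The proof has three parts:

\begin{itemize}
\item Section \ref{sec:lib}: A family of $O(n^\varepsilon)$ subgraphs such that every replacement path is a concatenation of $O(1)$ shortest paths of these subgraphs. It takes the place of the restoration lemma of Afek et al.~\cite{ABK02}, which holds neither for directed graphs nor for vertex failures. Covering replacement paths by subgraphs is an idea of Weimann and Yuster \cite{WY13}, whose family grows with the number of arcs in the path. We also use round-trip balls \cite{RTZ08} and heavy paths \cite{ST83}.
\item Section \ref{sec:loc}: Order the paths that leave a vertex from left to right, and cut this order into $b$ intervals. With $O(bn^\varepsilon)$ space we find $O(1)$ intervals, one of which contains the replacement path. The proof combines Ramsey's theorem with crossing parity in the style of Hanani and Tutte \cite{T70}. Grouping objects that few tests distinguish goes back to Chazelle and Welzl \cite{CW89}. Voting among weak predictors that are encoded by examples is from Freund \cite{F95} and Moran and Yehudayoff \cite{MY16}.
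\item Section \ref{sec:ds}: The data structure. As in \cite{CGL23}, a query advances along the path through boundary vertices of a decomposition with few levels.
\end{itemize}

The preprocessing takes polynomial time, with an exponent that depends on $k$. This exponent and the hidden constants are very large, and we do not try to reduce them.

\begin{table}[t]
\centering
\small
\begin{tabular}{|c|c|c|c|}
\hline
Reference & Failures & Space & Query time\\
\hline
\cite{DP09} & $k\ge2$ vertices & $\tilde O(n^k)$ & $\tilde O(1)$\\
\cite{DG24} & $k$ edges, undirected & $\tilde O(n^2)$ & $\tilde O(1)$\\
\cite{DTCR08} & one vertex & $\tilde O(n^2)$ & $O(1)$\\
\cite{BLM12} & one vertex & $\tilde O(n^2/q)$ & $\tilde O(q)$\\
\cite{CMT22} & $k$ vertices & $n^{k+1+o(1)}/q^{2k}$ & $\tilde O(q)$\\
\cite{CMT22} & $k$ vertices & $\tilde O(n)$ & $\tilde O(\sqrt n)$\\
\rowcolor[gray]{0.9}
Theorem \ref{thm:main} & $k$ vertices & $n^{1+o(1)}$ & $\log^{6+o(1)}n$\\
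\cite{CGL23} & none & $n^{1+o(1)}$ & $\log^{2+o(1)}n$\\
\hline
\end{tabular}
\caption{Exact data structures that apply to planar graphs, for constant $k$ and $q\in[1,\sqrt n]$.}
\label{table:sum}
\end{table}

\section{Preliminaries}\label{sec:pre}

The input is a directed plane graph whose arcs have non-negative, polynomially bounded integer lengths. We modify it in three ways. We make it strongly connected by adding arcs that preserve planarity and are so long that using one signals an infinite distance. We subdivide every arc, so that the failure of an arc becomes the failure of a vertex. Finally, we add an arc from every original vertex to a new leaf, called its \emph{target}. Call the result $G$, and let $n$ bound both its number of vertices and its number of arcs. After scaling, all lengths are positive integers. Every arc of $G$ is a shortest path.

Multiplying the lengths by a large polynomial and adding small random integers preserves all strict inequalities between lengths of paths. It also makes shortest paths unique in any given polynomial number of subgraphs \cite{MVV87}. We perturb in this way a constant number of times, and recover the original distances by rounding. In particular, shortest paths are unique in $G-F$ whenever $|F|\le k$. All random choices in the paper can be verified during preprocessing, so the answers are always correct.

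Paths are simple and directed. We write $\pi_H(a,b)$ for the shortest path from $a$ to $b$ in $H$, and $d_H(a,b)$ for its length. We fix an integer $h$ and let $K=\lceil n^{1/h}\rceil$. Constant factors may depend on $k$ and $h$.

\subsection{Decomposition}\label{sec:decomp}

We use a coarse form of the recursive $r$-decomposition of \cite{F87,N11}. A \emph{piece} is a set of arcs together with their endpoints. Its \emph{boundary} $\partial P$ consists of its vertices that are incident to arcs outside it. The only piece of depth $0$ is $G$, and a piece of depth $j\le h$ will have at most $m_j=K^{h-j}$ arcs.

Let $P$ have depth $j<h$. Recursive use of the separator theorem \cite{LT79} orders its arcs so that every prefix shares $O(\sqrt{m_j})$ vertices with the remaining arcs. Assign every vertex of $\partial P$ to one incident arc of $P$. Cut the order into $O(K)$ intervals, each with at most $m_j/K$ arcs and $|\partial P|/K+2$ assigned vertices. These intervals are the children of $P$. A child has at most $|\partial P|/K+O(\sqrt{m_j})$ boundary vertices, which by induction is $O(\sqrt{m_j})$.

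For $0\le j<h$ let $V_j$ be the set of vertices that belong to more than one piece of depth $j+1$. Let $V_{-1}=\emptyset$ and $V_h=V(G)$. These sets are nested. For $x\in V_j$, let $N_j(x)$ be the set of vertices of $V_j$ that share a piece of depth $j$ with $x$. There are $O(K^j)$ pieces of depth $j$, each with $O(K\sqrt{m_j})$ vertices of $V_j$. Hence
\begin{equation}\label{eq:size}
\sum_{j=0}^h\sum_{x\in V_j}|N_j(x)|=O(nK^2).
\end{equation}
A \emph{step of depth $j$} along a path goes from a vertex $x\in V_j$ to the last vertex of the path that is in $N_j(x)$.

\begin{lemma}\label{lem:steps}
Every path can be traversed in at most $2h+1$ steps.
\end{lemma}

\begin{proof}
Begin with a step of depth $h$. As long as a step of depth $j$ ends in $V_{j-1}$, continue with a step of depth $j-1$. Eventually a step of some depth $j$ goes from $x$ to $z\notin V_{j-1}$. Then $z$ is in a single piece of depth $j$, and this piece contains $x$. The path cannot leave the piece before its next vertex in $V_j$, which would be in $N_j(x)$. So $z$ is the last vertex of the path in $V_j$. If $z$ is not the end of the path, the rest of the path lies in one piece of depth $j+1$, and a step of depth $j+1$ reaches the last vertex in $V_{j+1}$. We continue in this way down to depth $h$.
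\end{proof}

\subsection{Order and Crossings}\label{sec:cross}

The paths that start at a vertex $x$ form a tree under the prefix relation. This tree inherits a plane embedding from $G$. We order the paths by a left-first preorder of the tree, starting at a fixed arc out of $x$, and call this the \emph{order at $x$}. The extensions of a path form an interval. If neither of two paths is a prefix of the other, then all their extensions compare as they do.

We add sets of arcs modulo $2$. A \emph{chain} is a set of arcs in which every vertex of odd degree is a leaf of the graph, and these leaves are its \emph{ends}. If the chains $X,X'$ have no common end, draw them as curves in general position that follow their arcs closely. The parity $\crs(X,X')$ of the number of crossings does not depend on the drawing, and is bilinear. A chain $Z$ without ends is \emph{closed}. A face, or a leaf in that face, is \emph{inside} $Z$ if a curve from the infinite face to it crosses $Z$ an odd number of times. For closed $Z$, the value $\crs(X,Z)$ is the parity of the number of ends of $X$ inside $Z$.

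\begin{lemma}\label{lem:alt}
Let $A_1,A_2,B_1,B_2$ be paths from $x$ such that $A_1+A_2$ and $B_1+B_2$ are chains. Assume that every $A_s$ meets every $B_t$ only in a common proper prefix. Then $\crs(A_1+A_2,B_1+B_2)=1$ if and only if exactly one of $B_1,B_2$ lies between $A_1$ and $A_2$ in the order at $x$.
\end{lemma}

\begin{proof}
The two chains meet only along common prefixes, so we may count the crossings in the plane tree formed by the prefixes of the four paths. A neighborhood of this tree is a disk. Two chords of a disk cross an odd number of times exactly when their endpoints alternate.
\end{proof}

\subsection{Shortest Paths Without Failures}

We use the following result of \cite{CGL23} as a black box: a directed planar graph with non-negative lengths has a data structure of size $n^{1+o(1)}$, constructible in polynomial time, that reports any distance in $\log^{2+o(1)}n$ time.

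Fix a spanning tree of the dual of $G$. For a target $y$, let $\gamma_y$ be the path in this tree from the infinite face to the face of $y$. Appendix \ref{apx:ops} derives the next lemma from the black box.

\begin{lemma}\label{lem:ops}
Let $H$ be a subgraph of $G$ with unique shortest paths. With $n^{1+o(1)}$ space we can do each of the following in $\log^{4+o(1)}n$ time:
\begin{enumerate}[(i)]
\item decide whether a given vertex is on $\pi_H(a,b)$, and find its distance from $a$;
\item compare $\pi_H(x,y)$ and $\pi_H(x,y')$ in the order at $x$;
\item find the parity of the number of arcs of $\pi_H(a,b)$ that $\gamma_y$ crosses.
\end{enumerate}
\end{lemma}

If a closed chain is given as a sum of $O(1)$ such paths, possibly from different subgraphs, then (iii) tells whether $y$ is inside it.

\section{A Small Library of Subgraphs}\label{sec:lib}

This section reduces replacement paths to ordinary shortest paths. It does not use planarity. Let $H$ be a subgraph of $G$ with unique shortest paths. We construct a family $\mathcal Y$ of vertex sets, whose deletion will remove a failure without harming a long part of the replacement path.

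Let $\Ball(r,\rho)=\{v: d_H(r,v)+d_H(v,r)\le\rho\}$. This round-trip distance is symmetric and satisfies the triangle inequality. A ball that contains $v$ also contains $\pi_H(r,v)$ and $\pi_H(v,r)$. It is therefore spanned by an \emph{out-tree} of shortest paths from $r$ and by an \emph{in-tree} of shortest paths to $r$.

Decompose each of these trees into heavy paths \cite{ST83}. The \emph{light depth} of a vertex is the number of light arcs between it and the root, and is $O(\log n)$. Label the vertices of the tree by distinct $h$-digit numbers in base $K$, consecutively along every heavy path. A \emph{pattern} specifies a direction (in or out), a light depth, and the values of at most $2k$ of the digits. It \emph{selects} from a ball the vertices that have this light depth and these digits in the tree of this direction.

For each $i\in\{0,\dots,h\}$ choose $O(K\log n)$ \emph{center sets}, by taking every vertex with probability $K^{-i-1}$. Let $B\subseteq B'$ be concentric balls with $K^i\le|B|\le|B'|<K^{i+1}$. With probability at least $1/(4K)$, one such set has exactly one vertex in $B'$, and this vertex is in $B$. There are at most $n^3$ pairs of concentric balls, so we may assume that every pair as above has a center set with this property.

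The family $\mathcal Y$ contains all center sets. In addition, for every center set $X$, every pattern, and each of the $O(\log n)$ relevant powers of two $\rho$, it contains the union over $r\in X$ of the vertices that the pattern selects from $\Ball(r,\rho)$. Thus $|\mathcal Y|=O(K^{2k+1}\log^3n)$.

Given $F\subseteq V(H)$, call a path \emph{good} if it is a single arc, or a shortest path of $H$, or avoids some $Y\in\mathcal Y$ with $Y\cap F\ne\emptyset$.

\begin{lemma}\label{lem:good}
If $|F|\le k$, then every shortest path of $H-F$ is a concatenation of $O(1)$ good paths.
\end{lemma}

\begin{proof}
We prove the claim for paths of length at most $\lambda$, by induction on
\[
\Phi(\lambda)=\sum_{f\in F}\big\lfloor\log_K|\Ball(f,4\lambda)|\big\rfloor\le kh .
\]
It suffices to cut such a path into $O(1)$ parts, each of which is good or has length at most some $\lambda'$ with $\Phi(\lambda')<\Phi(\lambda)$.

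\emph{Reduction to one ball.} Repeatedly cut off the minimal prefix that is not a shortest path of $H$, until what remains is a shortest path. Each resulting portion is a shortest path followed by an arc. The shortest path of $H$ between its endpoints contains a failure, which we take as the label of the portion. Let $f$ be the label of the first portion, and consider the last portion with the same label. Every vertex between these two portions lies on a closed walk through $f$ of length at most $\lambda$. Repeat this with the portions that follow, where the label $f$ does not occur. Apart from $O(k)$ good paths we get at most $k$ subpaths, each contained in $\Ball(f,\lambda)$ for some $f\in F$.

Let $\sigma$ be one of these subpaths, and let $i=\lfloor\log_K|\Ball(f,4\lambda)|\rfloor$. If $i=0$, some center set meets $\Ball(f,4\lambda)$ exactly in $f$, so $\sigma$ is good. Otherwise, let $\rho$ be the least power of two with $|\Ball(f,\rho)|\ge K^i$. Then $\rho/2<4\lambda$ and $\Phi(\rho/8)<\Phi(\lambda)$. A subpath of length at most $2\rho$ can be cut into $O(1)$ arcs and paths of length at most $\rho/8$, so it needs no further attention. In particular we may assume that $\rho\le\lambda$.

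Take a center set with exactly one vertex $r$ in $\Ball(f,4\lambda)$, where $r\in\Ball(f,\rho)$. The ball $B=\Ball(r,\rho)$ contains $f$. The balls of radius $\rho$ around the other centers do not meet $\sigma$.

\emph{Reduction to one tree.} Let $p$ be the first vertex of $\sigma$ in $B$ for which $\pi_H(p,r)$ avoids $F$. Remove the longest subpath of length at most $2\rho$ that starts at $p$, together with the arcs before and after it. If $p$ does not exist, remove nothing and regard all of $\sigma$ as preceding $p$. Every vertex of $\sigma$ in $B$ before $p$ has a failed ancestor in the in-tree. Every vertex $q\in B$ after the removed subpath has a failed ancestor in the out-tree. Otherwise the walk from $p$ through $r$ to $q$ would avoid $F$ and be shorter than the part of $\sigma$ between them. So it remains to handle a subpath $\sigma'$ whose vertices in $B$ all have failed ancestors in the same tree.

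\emph{Choosing the patterns.} Let $f'$ be a failure of minimum light depth $\ell$ in this tree. A vertex of $\sigma'$ of light depth $\ell$ is on the same heavy path as its failed ancestor. The failures cut the heavy paths that contain them into at most $2k$ failure-free subpaths, which we call \emph{gates}. The \emph{level} of a vertex of a gate is the most significant digit position in which its number differs from that of $f'$. The level is monotone along each gate.

A gate is a shortest path of $H$ that avoids $F$. Hence, if two vertices appear in the same order on the gate and on $\sigma'$, then the two paths coincide between them. It follows that $\sigma'$ visits its maximal common subpaths with the gate in the order opposite to the gate. At most $h$ of these common subpaths contain more than one level. We cut them out of $\sigma'$, and they are good. The levels of the remaining visits to the gate form a monotone sequence. So after cutting out $O(kh)$ more arcs, each part of $\sigma'$ visits at most one level in every gate.

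For each such part, take the pattern with light depth $\ell$ that agrees with $f'$ in the digits at the visited levels. There are at most $2k$ of these levels. The pattern selects $f'$ and no vertex of the part, so the part is good.
\end{proof}

Start with $H=G$ and apply the construction recursively to every graph $H-Y$, to depth $k$. Before each level, perturb the lengths so that its graphs have unique shortest paths. A path that is shortest for the final lengths is also shortest for the earlier ones, so Lemma \ref{lem:good} applies at every level. A subpath of a shortest path of $H-F$ that avoids $Y$ is a shortest path of $(H-Y)-F$, and if $Y$ meets $F$ then fewer failures remain. We call the graphs of this recursion the \emph{library}, and their shortest paths \emph{library paths}. Since every arc is a shortest path of $G$, we obtain:

\begin{theorem}\label{thm:lib}
The library consists of $O(K^{k(2k+1)}\log^{3k}n)$ subgraphs of $G$. For every $F$ with $|F|\le k$, every shortest path of $G-F$ is a concatenation of $O(1)$ library paths.
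\end{theorem}

From now on we keep the data structure of Lemma \ref{lem:ops} for every graph of the library. Any replacement path can then be stored in $O(1)$ words.

\section{Locating a Replacement Path}\label{sec:loc}

Fix a source $x$. In this section a \emph{query} $Q$ consists of a target $y$ and a list $f_1,\dots,f_k$ of failures, with repetitions allowed, such that $y$ is reachable from $x$ without them. Let $R(Q)$ be its replacement path and let $T(Q)=\pi_G(x,y)$. Our goal is to locate $R(Q)$ in the order at $x$, although we know only $y$ and the failures.

We will often use one consequence of uniqueness. If two subpaths of replacement paths have the same first vertex and the same last vertex, and each avoids the failures of the other, then they are equal. This includes the paths $T(Q)$, which have no failures.

\subsection{The Type of a Query}

Let $S$ be a set of queries, called \emph{examples}, and let $W$ be the set of their failures. The \emph{type} of a query $Q$ with respect to $S$ consists of the answers to the following questions, for all $a\le k$, $Q'\in S$ and $w\in W$:
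\begin{enumerate}[(i)]
\item Is $f_a=w$?
\item Is $f_a$ on $R(Q')$? If both $f_a$ and $w$ are on it, which comes first?
\item Is $y$ inside the closed chain $R(Q')+T(Q')$?
\item How do $T(Q)$ and $T(Q')$ compare in the order at $x$?
\end{enumerate}
If $|S|=O(1)$, then by Lemma \ref{lem:ops} and Theorem \ref{thm:lib} we can store $S$ in $O(1)$ words and find the type of a query in $\log^{4+o(1)}n$ time.

\begin{lemma}\label{lem:types}
The number of types with respect to $t\ge2$ examples is at most $t^{C}$, where $C$ depends only on $k$.
\end{lemma}

\begin{proof}
Cut all the paths $R(Q')$ and $T(Q')$ at the vertices of $W$. We get $m=O(kt^2)$ segments. If $u$ precedes $v$ on two segments, then these segments coincide from $u$ to $v$. Lemma \ref{lem:sig} in Appendix \ref{apx:sig} shows that such paths divide the vertices into $O(m^6)$ classes according to the paths that contain them, and divide the faces into $O(m^6)$ classes according to the closed sums of paths that enclose them. For $f_a\notin W$, the class of $f_a$ determines (i) and (ii). The class of the face of $y$ determines (iii). There are at most $2t+1$ outcomes for (iv).
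\end{proof}

\subsection{Queries That Look Alike}

Let $c=3(2k+1)^3+1$, and let $I_1<\dots<I_c$ be disjoint intervals of the order at $x$. A \emph{bundle} is a list of queries $Q^1,\dots,Q^c$ with $R(Q^\alpha)\in I_\alpha$. A sequence of bundles is \emph{blurred} if the following holds for any three of its bundles: the queries of the first all have the same type with respect to any pair consisting of a query of the second and a query of the third. The next lemma is the heart of the paper.

\begin{lemma}\label{lem:blur}
There is a number $L$, depending only on $k$, such that no sequence of $L$ bundles is blurred.
\end{lemma}

\begin{proof}
Assume that there is a long blurred sequence, and let $R_i^\alpha$ be the replacement path of query $\alpha$ in bundle $i$. The \emph{cluster} $(i,a)$ is the set of the $a$-th failures of the queries of bundle $i$. Questions (i) and (ii) give three facts. A path of another bundle contains all of the cluster or none of it. Clusters of different bundles are disjoint, or consist of the same single vertex. If a path contains disjoint clusters of two different bundles other than its own, then one of them entirely precedes the other.

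Label each pair of bundles $i<j$ by the pairs $(a,a')$ for which $(i,a)=(j,a')$. Label each triple of bundles by the following \emph{record}, for every $\alpha$. For each of the three bundles, the record names the first cluster of the other two that its path number $\alpha$ meets, or says that there is none. A cluster is named by the position of its bundle in the triple and by its index, and ties are broken by a fixed rule. By Ramsey's theorem there are four bundles, which we number $1,2,3,4$, all of whose pairs have the same label and all of whose triples have the same label.

If $(i,a)=(j,a')$ for all $i<j$, then all these clusters are one vertex. It fails in every query of the four bundles, and so lies on none of their paths. Thus there are no ties between different bundles, and a recorded cluster lies entirely before all failures of the third bundle on the path. There are $(2k+1)^3$ possible records, so four indices $\alpha<\beta<\gamma<\delta$ have the same record. From now on we consider only these indices.

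\emph{Case 1: the paths of the middle bundle of a triple meet no cluster of the other two.} Then the paths of each of the bundles $2$ and $3$ avoid the failures of the other. So a path of bundle $2$ meets a path of bundle $3$ only in a common prefix. If their indices differ then the paths differ, so their targets differ and the prefix is proper. Let $A=R_2^\alpha+R_2^\gamma$ and $B=R_3^\beta+R_3^\delta$. Lemma \ref{lem:alt} gives $\crs(A,B)=1$.

Let $A'$ and $B'$ be the corresponding sums of the paths $T(Q)$. By question (iii), the two targets of $A$ are on the same side of the closed chain $B+B'$, so $\crs(A,B)=\crs(A,B')$. Similarly, the two targets of $B'$ are on the same side of $A+A'$, so $\crs(A,B')=\crs(A',B')$. By question (iv) and Lemma \ref{lem:alt}, $\crs(A',B')=0$. This is a contradiction.

\emph{Case 2: they meet some cluster.} By symmetry we may assume that they meet the last bundle of the triple first. Then the paths of bundle $2$ meet bundle $3$. The triple $2,3,4$ therefore shows that the paths of the first bundle of a triple also meet a cluster. If this cluster belongs to the middle bundle, then bundle $1$ meets $2$ before $3$, and bundle $3$ meets $4$ before $1$. If it belongs to the last bundle, then bundle $1$ meets $3$ before $2$, and bundle $2$ meets $3$ before $1$. In both cases there are bundles $j\ne j'$ and clusters $C,C'$ with the following property. The paths of $j$ contain $C$ before any failure of $j'$, and the paths of $j'$ contain $C'$ before any failure of $j$.

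Let $C$ belong to bundle $i$, and let $p\in C$ be the failure of query $\beta$ of that bundle. Let $A_1$ and $A_2$ be the prefixes of $R_j^\alpha$ and $R_j^\gamma$ that end at $p$. The path $R_i^\beta$ lies between $R_j^\alpha$ and $R_j^\gamma$ in the order at $x$, so it extends every common prefix of theirs. It avoids $p$, and hence $A_1\ne A_2$. In the same way, let $p'\in C'$ be the failure of query $\gamma$. The prefixes $B_1$ of $R_{j'}^\beta$ and $B_2$ of $R_{j'}^\delta$ that end at $p'$ are different.

Each of $A_s$ and $B_t$ avoids the failures of the other, so they meet only in a common prefix. If $p$ were on $B_t$, then both $A_1$ and $A_2$ would equal the prefix of $B_t$ that ends at $p$. So $p$ is on neither $B_1$ nor $B_2$, and likewise $p'$ is on neither $A_1$ nor $A_2$. Hence the common prefixes are proper, and $A_1<B_1<A_2<B_2$. By Lemma \ref{lem:alt} the closed chains $A_1+A_2$ and $B_1+B_2$ cross an odd number of times, which is impossible in the plane.
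\end{proof}

\subsection{Prediction by Voting}

Fix at most $10c$ disjoint intervals of the order at $x$, and consider only queries whose replacement path is in one of them. A \emph{predictor} consists of a set of examples and a table that assigns to every type a list of fewer than $c$ intervals. It \emph{succeeds} on $Q$ if the interval of $R(Q)$ is in the list of the type of $Q$.

\begin{lemma}\label{lem:weak}
There is a number $t_0$, depending only on $k$, such that for every distribution $\mu$ on queries some predictor with at most $t_0$ examples succeeds with probability at least $1/4$.
\end{lemma}

\begin{proof}
Let $\theta=2^{-10c-1}(20c)^{-c}$ and $\eta=\theta^L/(2L^3c^4)$. Let $e(t)$ be the entropy, in nats, of the type of a random query, averaged over a set $S$ of $t$ independent examples drawn from $\mu$. By Lemma \ref{lem:types}, $e(t)\le C\ln t$. So $e(t+2)-e(t)\le\eta$ for some $t\le t_0$, where $t_0$ depends only on $k$.

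Call random queries \emph{twins} if they are obtained by drawing a type with respect to $S$ according to $\mu$, and then drawing each of them independently from $\mu$ conditioned on this type. Let $Q',Q''$ be two further independent examples. Adding examples refines the types, so $e(t+2)-e(t)$ is at least the average entropy of the type with respect to $\{Q',Q''\}$ given the type with respect to $S$. Two independent samples from a distribution $(p_i)$ differ with probability $\sum p_i(1-p_i)\le\sum p_i\ln(1/p_i)$. We can therefore fix $S$ so that two twins have different types with respect to $\{Q',Q''\}$ with probability at most $\eta$.

An interval is \emph{frequent} for a type if its conditional probability is at least $1/(20c)$. A type is \emph{mixed} if it has at least $c$ frequent intervals. Assume that the mixed types have total probability at least $1/2$. There are at most $2^{10c}$ sets of intervals, so for some $I_1<\dots<I_c$ a list of $c$ twins is a bundle with probability at least $\theta$. Draw $L$ such lists independently. They are all bundles with probability at least $\theta^L$. Every single query in them has distribution $\mu$. By the union bound, the condition on types in the definition of a blurred sequence fails with probability at most $L^3c^4\eta<\theta^L$. So a blurred sequence of $L$ bundles exists, contrary to Lemma \ref{lem:blur}.

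Hence the types that are not mixed have probability more than $1/2$. Assign to each of them its frequent intervals. These carry at least half of its probability.
\end{proof}

By the minimax theorem there is a distribution on such predictors that succeeds on every fixed query with probability at least $1/4$. There are at most $n^{k+1}$ queries. By the Chernoff bound there is a multiset of $O(\log n)$ predictors, at least a fifth of which succeed on each query. We call it a \emph{filter}. Given a query, the filter returns the intervals that appear in at least a fifth of the lists. There are at most $5c$ of them, and the correct one is included. A filter takes $O(\log n)$ space and $\log^{5+o(1)}n$ time. It can be found in polynomial time by linear programming, since the number of predictors is polynomial.

Now let the order at $x$ be partitioned into $b\le n^{O(1)}$ intervals. Build a complete binary tree over them, in which each node stands for the union of the intervals below it. Cut this tree into $O(1)$ layers of \emph{blocks}, which are subtrees of height at most $\lceil\log_2K\rceil$. For each block, store a filter for every set of at most $10c$ of its nodes of equal depth.

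A query descends in a block from its root and maintains at most $5c$ nodes. It replaces them by their children and applies the filter of the resulting set. At the bottom of the block it continues from each surviving node separately. It uses $O(\log n)$ filters in total. There are $O(b)$ blocks, each with $O(K^{10c})$ filters, so we have:

\begin{theorem}\label{thm:loc}
Let the order at $x$ be partitioned into $b\le n^{O(1)}$ intervals. With $O(bK^{10c}\log n)$ space in addition to the library, we can find in $\log^{6+o(1)}n$ time, for any query $Q$, a set of $O(1)$ intervals one of which contains $R(Q)$.
\end{theorem}

\section{Almost-Linear-Space Data Structure}\label{sec:ds}

We now combine the two theorems. A query follows the replacement path in a constant number of moves, and has a constant number of candidates for each move.

\subsection{The Preprocessing Algorithm}

Construct the decomposition and the library. For every $j$ and $x\in V_j$, define the \emph{dictionary}
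\[
D_j(x)=\{\pi_H(x,z): H\text{ is in the library and } z\in N_j(x)\}.
\]
Store each of these paths by $H$, $z$ and its length.

The extensions of a dictionary path form an interval of the order at $x$. The ends of these intervals partition the order into at most $2|D_j(x)|+1$ intervals. All paths in one of them have the same longest prefix that belongs to $D_j(x)$, and we record this prefix. We build the data structure of Theorem \ref{thm:loc} for this partition. By \eqref{eq:size} and Theorem \ref{thm:lib}, the total space is
\[
n^{1+o(1)}K^{2+k(2k+1)+10c}=n^{1+O(k^3/h)+o(1)},
\]
where the constant in the exponent is absolute.

\subsection{The Query Algorithm}

Let $u,v,F$ be given, with $u,v\notin F$, and let $y$ be the target of $v$. We may assume that $F\ne\emptyset$. The \emph{moves} from a vertex $x$ are defined as follows. For each $j$ with $x\in V_j$, apply Theorem \ref{thm:loc} to $y$ and $F$ in the data structure of $D_j(x)$. Take the dictionary path recorded for each returned interval, and test with Lemma \ref{lem:ops}(i) whether it avoids $F$. If it does, we may move along it to its last vertex.

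Let $g=O(1)$ be the bound on the number of library paths in Theorem \ref{thm:lib}. We enumerate all sequences of at most $g(2h+1)$ moves from $u$. We return the least length of a sequence that ends at $y$, or $\infty$ if there is none. There are $O(1)$ sequences, so this takes $\log^{6+o(1)}n$ time.

Every sequence is a walk in $G-F$, so the answer is never too small. Conversely, assume that the replacement path $R$ from $u$ to $y$ exists, and cut it into at most $g$ library paths. Suppose that we have followed $R$ to a vertex $x\in V_j$ on one of them, which ends at $w$. Let $z$ be the last vertex of $N_j(x)$ on $R$ between $x$ and $w$. The part of $R$ from $x$ to $z$ is in $D_j(x)$.

The part of $R$ from $x$ to $y$ is the replacement path from $x$. So one of the moves follows its longest prefix in $D_j(x)$. This prefix ends at a vertex of $N_j(x)$, which is either $z$ or a vertex beyond $w$. In other words, the move either makes a step of depth $j$ along the current library path, or passes its end. By Lemma \ref{lem:steps}, $2h+1$ moves suffice to reach or pass $w$. Hence one of the enumerated sequences is $R$.

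For a given $\varepsilon$, take $h$ to be a large multiple of $k^3/\varepsilon$. Alternatively, let $h$ grow with $n$ so slowly that all factors that depend only on $k$ and $h$ are $O(\log\log n)$. This gives our main result.

\begin{theorem}\label{thm:main}
Let $k$ be a constant. A directed planar graph with $n$ vertices and non-negative, polynomially bounded integer lengths has a data structure of size $n^{1+o(1)}$ that, given two vertices and a set $F$ of at most $k$ vertices or arcs, reports their exact distance in the graph without $F$ in $\log^{6+o(1)}n$ time. For any constant $\varepsilon>0$, a data structure of size $O(n^{1+\varepsilon})$ with this query time can be constructed in expected polynomial time.
\end{theorem}

\appendix

\section{Counting the Classes in Lemma \ref{lem:types}}\label{apx:sig}

Two directed shortest paths may cross many times, so a few paths may bound many regions. We show that most of these regions cannot be told apart.

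\begin{lemma}\label{lem:sig}
Consider $m$ paths in a plane graph, such that two paths that both visit $u$ before $v$ coincide from $u$ to $v$. Call two vertices equivalent if they are on the same paths. Call two faces equivalent if they are inside the same closed sums of these paths. Then there are $O(m^6)$ classes of each kind.
\end{lemma}

\begin{proof}
The vertices that are on no path form one class. Unless all the paths are trivial, every face is equivalent to a face incident to an arc of some path. So fix a path $A$. It suffices to bound by $O(m^5)$ the number of classes of its vertices and of the faces to the left of its arcs; the right side is symmetric. Divide $A$ into $m^2$ vertex-disjoint parts that share the first occurrences of these classes evenly. It is enough to find one part with $O(m^3)$ classes.

A \emph{run} of a path $B\ne A$ is a maximal common subpath of $B$ and $A$, possibly a single vertex. The path $B$ visits its runs in the order opposite to $A$. For a part $I$, the \emph{stretch} $B_I$ is the minimal subpath of $B$ that contains all the runs contained in $I$. Suppose that $B_I$ meets $B'_I$ for three parts $I$. Then $B$ and $B'$ visit a common vertex of the stretches of the last part before a common vertex of the stretches of the first. They coincide in between, so their stretches for the middle part are equal. Thus, for each pair of paths, there are at most two parts whose stretches meet without being equal. We choose a part $I$ in which any two stretches are equal or vertex-disjoint, and identify equal stretches.

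For each path $B$, mark in $I$ the endpoints of the first and last runs of $B_I$, and the endpoints of runs that extend outside $I$. Deleting the $O(m)$ marked vertices leaves $O(m)$ subpaths. We show that each such subpath $J$ has $O(m^2)$ classes. Every path contains $J$, or avoids $J$, or meets $J$ only in a stretch that has runs both before and after $J$. Call these stretches \emph{active}, and let $m'\le m$ be their number. A vertex of $J$ is on at most one active stretch, so there are at most $m+1$ classes of vertices.

Walk along the left side of $J$, and keep for each active stretch the parity of the number of its arcs that we have crossed. This vector determines the class of the current face. Call an arc $e$ of $J$ \emph{free} if it is on no active stretch. Each active stretch has exactly one subpath between consecutive runs that starts after $e$ and ends before $e$. Cutting the sphere along $A$ gives a disk, in which these subpaths are disjoint chords that separate the left copy of $e$ from the right copy. So they are ordered from left to right.

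Between consecutive free arcs there is at most one run of an active stretch. When we pass it, the chord of this stretch is replaced and the other chords stay. Each of the old and new chords is first in the order if it is attached to the left side of the run, and last otherwise. If both are attached to the same side, neither the order nor the vector changes. Otherwise the stretch moves from one end of the order to the other, and its parity flips. The two directions of this rotation are inverse operations, so the vector depends only on the net number of rotations modulo $2m'$. This gives $O(m)$ vectors at free arcs. The vector at any other arc differs from one of them in at most one coordinate, unless $J$ lies in a single run, where the vector is constant.
\end{proof}

\section{The Operations of Lemma \ref{lem:ops}}\label{apx:ops}

Give the arcs of $G$ outside $H$ a very large length and perturb again. We may then assume that $H$ has the same arcs as $G$. Operation (i) is the test $d_H(a,v)+d_H(v,b)=d_H(a,b)$.

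\paragraph{Sums along a path.}
Let $\varphi$ be a polynomially bounded integer function on the arcs. Replace each length $\ell(e)$ by $M\ell(e)+\varphi(e)$, for a large polynomial $M$. Shortest paths do not change. One more copy of the data structure of \cite{CGL23} therefore reports the sum of $\varphi$ along any shortest path. In particular we can count its arcs.

\paragraph{Binary search on a path.}
We isolate a vertex by sampling, as in graph sketches \cite{AGM12}. For every $i\le\lceil\log_2n\rceil$, take $O(\log n)$ random vertex sets of density $2^{-i}$. For each set, let $\varphi(e)$ be the index of the head of $e$ if the head is in the set, and $0$ otherwise. Consider a shortest path with $s\ge2$ arcs, where $s\le2^i<2s$. With constant probability, a set of density $2^{-i}$ contains exactly one of the $s$ heads, and this head is in the middle third of the path. We may assume that every shortest path has such a set. The sum of $\varphi$ then names a vertex in the middle third, which we can verify by (i) and by counting arcs.

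A binary search along a shortest path thus takes $O(\log^2n)$ distance queries. It finds the vertex where two shortest paths with a common source diverge, or where two with a common destination merge, together with their arcs at this vertex. The cyclic order of these arcs gives (ii).

\paragraph{Crossings of two shortest paths.}
Attach to each vertex $v$ that is not a target two leaves $v^+$ and $v^-$, with arcs $v^+\to v$ and $v\to v^-$ that are consecutive around $v$. Put one more leaf $o$ in the infinite face, with an arc from it to a vertex of that face that is not a target. Let $P=\pi(s,t)$ and $P'=\pi(s',t')$, where $s,s',t,t'$ are distinct leaves. We show how to compute $\crs(P,P')$.

Replace every vertex that is not a leaf by a directed cycle of negligible length, with one incident arc at each vertex of the cycle, and perturb. This does not change $\crs(P,P')$. Fix a straight-line drawing. Every vertex now has in-degree or out-degree at most one, so the angle by which a path turns at a vertex is determined by one of its arcs. The total turning angle of a shortest path between leaves is therefore a sum along the path, which we can compute with error $O(1/n)$.

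Let $U=\pi(s,t')$ and $U'=\pi(s',t)$, and let $\Delta=d(s,t)+d(s',t')-d(s,t')-d(s',t)$. By exchanging suffixes, $\Delta\ge0$ if $P$ meets $P'$, and $\Delta\le0$ if $U$ meets $U'$. There are three cases.

If $\Delta<0$, then $\crs(P,P')=0$.

If $\Delta=0$ and $P$ meets $P'$, then exchanging their suffixes at any common vertex gives $U$ and $U'$, by uniqueness. So $P\cap P'$ is a single subpath. It starts where $P$ merges with $U'$ and ends where $P$ diverges from $U$. We test whether the latter vertex is on $P'$. If it is not, the paths are disjoint. If it is, the cyclic orders at the two ends of the common subpath tell whether they cross.

If $\Delta>0$, then $U$ and $U'$ are disjoint. Each of $P,P'$ meets each of $U,U'$ only in a common prefix or suffix. Along this common part, shift $P$ or $P'$ slightly to the side on which it diverges or arrives, which we find by binary search. Join $P$, the reverse of $U'$, $P'$ and the reverse of $U$ by half-turns at the four leaves. The double points of the resulting closed curve are exactly the crossings of $P$ with $P'$. Its rotation number is determined by the four turning angles and the directions of the four half-turns. By Whitney's theorem \cite{W37}, the number of double points of a generic closed plane curve is congruent modulo $2$ to its rotation number plus one. This gives $\crs(P,P')$.

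\paragraph{Crossings with $\gamma_y$.}
The dual tree does not cross arcs that enter targets, so we may assume that $a$ and $b$ are not targets. Fix a vertex $r$ that is not a target, and consider the closed chain $Z=\pi(r,a)+\pi(a,b)+\pi(r,b)$. The parity of its crossings with $\gamma_y$ is $\crs(\pi(o,y),Z)$. This is the sum of the crossing parities of $\pi(o,y)$ with $\pi(r^+,a^-)$, $\pi(a^+,b^-)$ and $\pi(r^+,b^-)$. Indeed, the sum of these three paths differs from $Z$ only by two consecutive leaf arcs at $a$, which $\pi(o,y)$ does not cross.

It remains to subtract the crossings of $\gamma_y$ with $\pi(r,a)$ and $\pi(r,b)$. An arc of the shortest-path tree of $r$ is on $\pi(r,a)$ exactly when $a$ is in an interval of the preorder of this tree. It is crossed by $\gamma_y$ exactly when the face of $y$ is in an interval, possibly empty, of the preorder of the dual tree. So we count the rectangles that contain a point, among $O(n)$ fixed rectangles. A range tree does this with $O(n\log n)$ space in $O(\log^2n)$ time. This proves (iii).

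\end{document}
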